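# Purity for abelian schemes and $p$-divisible groups: the sharp criterion in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $(R,\mathfrak m)$ be a henselian regular local ring of mixed characteristic $(0,p)$ and dimension $d\ge2$, with regular parameters $x_1,\dots,x_d$. We prove that all abelian schemes on the punctured spectrum extend to $R$ if and only if all $p$-divisible groups do, if and only if $p\notin(x_1^p,\dots,x_d^p)+\mathfrak m^{d(p-1)}$. The condition is sufficient without the henselian hypothesis. The proof uses the prismatic Dieudonné theory of Anschütz and Le Bras.

## 1. Introduction

Throughout, $(R,\mathfrak m,k)$ is a regular local ring of mixed characteristic $(0,p)$ and dimension $d\ge 2$. We fix a regular system of parameters $x_1,\dots,x_d$ and put $U=\operatorname{Spec}R\setminus\{\mathfrak m\}$. A *finite flat group* is a commutative finite locally free group scheme.

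Following [VZ], $R$ is *quasi-healthy* if every abelian scheme over $U$ extends to $R$. A regular Noetherian scheme $X$, flat over $\mathbb Z_{(p)}$, is *healthy* if abelian schemes extend to $X$ from every open subset containing $X_{\mathbb Q}$ and the generic points of $X_{\mathbb F_p}$. Replacing abelian schemes by $p$-divisible groups gives the notions *$p$-quasi-healthy* and *$p$-healthy*. The problem is to determine which regular rings and schemes have these properties. It arises in the theory of integral models of Shimura varieties.

### Previous results

Grothendieck [Gr] proved purity for abelian schemes in characteristic zero. Faltings and Chai [FC, V.6] asserted it for all regular schemes of mixed characteristic. Raynaud and Gabber showed that it fails for $W(k)[[x,y]]/(p-(xy)^{p-1})$; see [dJO, §6].

To our knowledge, the best sufficient condition so far is

$$p\notin (x_1^p,\dots,x_d^p)+\mathfrak m^{2p-2}.\tag{♮}$$

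Vasiu and Zink [VZ, Theorem 3] proved that an equivalent form of (♮) makes $R$ quasi-healthy, and also $p$-quasi-healthy if $d=2$. Gabber and Vasiu [GV, Theorem 1] proved that (♮) makes $R$ $p$-quasi-healthy for every $d$. For a recent application of [VZ], see [Ga].

In the other direction, [GV, §1] notes, building on [VZ, Theorem 28], that a complete $R$ is not $p$-quasi-healthy if $x_1^p$ or $(x_1\cdots x_d)^{p-1}$ divides $p$. For generalizations of these examples, and for the necessity of (♮) when $R$ is henselian of dimension $2$, it refers to an unpublished manuscript, which we have not seen.

### New results

The correct condition depends on the dimension:

$$p\notin (x_1^p,\dots,x_d^p)+\mathfrak m^{d(p-1)}.\tag{∗}$$

**Theorem A.** *Consider the following statements.*

1. *$R$ satisfies (∗).*
2. *Every finite flat group over $U$ extends to a finite flat group over $R$, and short exact sequences extend to short exact sequences.*
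3. *$R$ is $p$-quasi-healthy.*
4. *$R$ is quasi-healthy.*

*Then (1) implies (2), (3) and (4). If $R$ is henselian, all four statements are equivalent. If moreover $d\ge3$, they are equivalent to the first half of (2).*

There is no restriction on $p$ or $k$. For $d=2$, (∗) is (♮), and we claim no priority in that case. For every $d\ge3$, (∗) is strictly weaker than (♮), and both its sufficiency and the resulting classification are new. When $R$ is not henselian and (∗) fails, we obtain a counterexample only over an étale neighbourhood. The global form of the classification is therefore the following.

**Corollary B.** *Let $X$ be a regular Noetherian scheme, flat over $\mathbb Z_{(p)}$. The following are equivalent.*

1. *Condition (∗) holds for $\mathcal O_{X,z}$ whenever $z\in X_{\mathbb F_p}$ and $\dim\mathcal O_{X,z}\ge2$.*
2. *Every quasi-compact étale $X$-scheme is healthy.*
3. *Every quasi-compact étale $X$-scheme is $p$-healthy.*

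**Corollary C.** *Such an $X$ is healthy and $p$-healthy in each of the following cases.*

1. *The special fibre is supported on a normal crossings divisor, its multiplicities are at most $p-1$, and no two branches of multiplicity $p-1$ meet. This includes all semistable schemes over a discrete valuation ring of absolute ramification index at most $p-2$.*
2. *The prime $p$ is odd and the completed local rings of $X_{\mathbb F_p}$ are $F$-pure.*

For example, if $p$ is odd, then $W(k)[[x_1,\dots,x_d]]/(p-x_1\cdots x_d)$ satisfies (∗) for every $d$, but satisfies (♮) only for $d\le 2p-3$. Also, the power series ring $W(k)[[x,y,z]]/(p-(xy)^{p-1})$ over the Raynaud–Gabber ring is quasi-healthy.

### Method

Anschütz and Le Bras [AL] define the Dieudonné module as an $\mathcal Ext^1$ into the prismatic structure sheaf. This is a crystal, so it can be evaluated on any prism, and on perfect prisms it classifies finite flat groups.

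We evaluate it on Noetherian prisms attached to an affine cover of $U$, and glue the results to the étale $\varphi$-module of the generic fibre. This gives a coherent sheaf on the punctured spectrum of $W(k)[[t_1,\dots,t_d]]$. The obstructions to extending it are modules of finite length, and a length count shows that they vanish under (∗). We then return to group schemes through a perfectoid cover.

Finite length obstructions appear for $d=2$ in [VZ, Lemma 12], with a different argument. Combining étale $\varphi$-modules with lattices along the special fibre is familiar from [DLMS]. The perfectoid classification was used for a different purity problem in [ČS].

### Two preliminary remarks

The ring $R/(x_1^p,\dots,x_d^p)$ has length $p^d$. Its socle has length one, is generated by $(x_1\cdots x_d)^{p-1}$, and is the image of $\mathfrak m^{d(p-1)}$. Thus (∗) says that $p$ generates an ideal of length at least $2$ in this ring. Equivalently,

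$$\operatorname{length}R/(p,x_1^p,\dots,x_d^p)\le p^d-2.\tag{∗′}$$

The ideal in (∗′) is generated by $p$ and the $p$-th powers of all elements of $\mathfrak m$. So (∗) is independent of the parameters. It is also unchanged by a flat local extension $R\to R'$ for which $\mathfrak mR'$ is the maximal ideal.

Since $\Gamma(U,\mathcal O)=R$, restriction from finite locally free $R$-schemes to $U$-schemes is fully faithful. We call this *Hartogs' principle*. In particular, a finite flat group $G$ over $U$ extends if and only if $\Gamma(G,\mathcal O_G)$ is finite free over $R$.

## 2. Modules on the punctured spectrum

In Sections 2 and 3, $R$ is complete and $k$ is perfect. Write

$$R=\mathfrak S/(E),\qquad \mathfrak S=W(k)[[t_1,\dots,t_d]],\qquad t_i\mapsto x_i,\qquad E\equiv p \bmod (t_1,\dots,t_d).$$

Let $\varphi$ be the Frobenius lift with $\varphi(t_i)=t_i^p$. It is finite free, and $(\mathfrak S,(E))$ is a prism. Let $\mathfrak n$ be the maximal ideal of $\mathfrak S$, and put $Y=\operatorname{Spec}\mathfrak S\setminus\{\mathfrak n\}$. Then $\varphi^{-1}(Y)=Y$.

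Let $(B,(E))$ be a prism in which $p,E$ is a regular sequence and $\varphi$ is flat. Define $\mathcal D(B)$ to be the category of pairs $(M,F)$, where

- $M$ is a finitely presented $B$-module of projective dimension at most $1$, killed by a power of $p$;
- $F:\varphi^*M\to M$ is an injective linear map whose cokernel is killed by $E$.

There is then a unique linear map $V:M\to\varphi^*M$ with $FV=E$ and $VF=E$, and morphisms commute with $V$. Define $\mathcal D(Y)$ in the same way, using coherent sheaves on $Y$ whose stalks have projective dimension at most $1$.

**Lemma 2.1.** *Assume (∗). Let $T$ be an $\mathfrak S$-module of finite length, and let $V:T\to\varphi^*T$ be a linear map with $E\cdot\varphi^*T\subset V(T)$. Then $T=0$.*

*Proof.* The module $C=\varphi^*k=\mathfrak S/(p,t_1^p,\dots,t_d^p)$ has length $p^d$, and $C/EC=R/(p,x_1^p,\dots,x_d^p)$. By (∗′), the kernel of $E$ on $C$ has length at most $p^d-2$.

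Let $r$ be the length of $T$. Since $\varphi$ is flat, $\varphi^*T$ has a filtration with $r$ graded pieces, each isomorphic to $C$. Taking the kernel of $E$ is left exact, so the kernel of $E$ on $\varphi^*T$ has length at most $r(p^d-2)$. Hence

$$2r\le\operatorname{length}(E\cdot\varphi^*T)\le\operatorname{length}V(T)\le r.$$

Therefore $r=0$. ∎

**Proposition 2.2.** *Assume (∗). Then $\Gamma(Y,-)$ maps $\mathcal D(Y)$ to $\mathcal D(\mathfrak S)$ and preserves short exact sequences.*

*Proof.* Let $\mathcal M\in\mathcal D(Y)$, and choose a finite $\mathfrak S$-module $M_0$ whose restriction to $Y$ is $\mathcal M$. The modules $\operatorname{Ext}^j_{\mathfrak S}(M_0,\mathfrak S)$ have finite length for $j\ge2$. Since $\dim\mathfrak S=d+1$, local duality shows that $H^i_{\mathfrak n}(M_0)$ has finite length for $i\le d-1$. Consequently $M=\Gamma(Y,\mathcal M)$ is finitely generated, and $H^i(Y,\mathcal M)$ has finite length for $1\le i\le d-2$.

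Flat base change gives $H^i(Y,\varphi^*\mathcal M)=\varphi^*H^i(Y,\mathcal M)$. So each $H^i(Y,\mathcal M)$ inherits maps $F,V$ with $FV=E$ and $VF=E$. By Lemma 2.1,

$$H^i(Y,\mathcal M)=0\qquad(1\le i\le d-2).$$

It follows that $H^j_{\mathfrak n}(M)=0$ for $j\le d-1$. By the Auslander–Buchsbaum formula, $M$ has projective dimension at most $1$. The map $F$ on $M$ is injective because $\Gamma$ is left exact. Thus $M\in\mathcal D(\mathfrak S)$.

Now let $0\to\mathcal M'\to\mathcal M\to\mathcal M''\to0$ be exact. The cokernel of $\Gamma(Y,\mathcal M)\to\Gamma(Y,\mathcal M'')$ is finitely generated and supported at $\mathfrak n$. It inherits $F$ and $V$, so it vanishes by Lemma 2.1. ∎

## 3. The Dieudonné sheaf of a group over $U$

This section does not use (∗). Fix an integer $n\ge1$.

### 3.1. Prismatic Dieudonné theory

Let $(B,(E))$ be a prism as in Section 2, and let $G$ be a finite flat group of $p$-power order over $B/E$. Let $M_B(G)$ be the value at $B$ of the sheaf $\mathcal Ext^1(G,\mathcal O_\Delta)$ on the absolute prismatic site of $B/E$. Frobenius induces a map $F:\varphi^*M_B(G)\to M_B(G)$.

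**Theorem 3.1** (Anschütz–Le Bras).

1. *For a map $B\to B'$ of such prisms, $M_B(G)\otimes_BB'\cong M_{B'}(G_{B'/E})$, compatibly with $F$.*
2. *If $B$ is perfect, then $M_B$ is an anti-equivalence from finite flat groups of $p$-power order over $B/E$ to $\mathcal D(B)$. Both $M_B$ and its inverse are exact.*

Part (1) is the crystal property [AL, Proposition 4.6.2]. Part (2) is [AL, Theorem 5.1.4], up to two differences in presentation.

First, that theorem uses the global Ext group. This equals $M_B(G)$, because $\mathcal Hom(G,\mathcal O_\Delta)$ vanishes on $p$-torsion-free prisms by [AL, Lemma 5.1.6]. Second, it includes $V$ in the data instead of requiring $F$ to be injective. The two definitions agree because $E$ is injective on a $p$-power torsion module of projective dimension at most $1$. Indeed, if the module is resolved by $0\to L_1\to L_0$, its $E$-torsion embeds in the $p$-torsion-free module $L_1/E$.

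The resolution $0\to\mathbb Z\to\mathbb Z\to\mathbb Z/p^n\to0$ gives $M_B(\mathbb Z/p^n)=(B/p^n,\varphi)$, naturally in $B$.

### 3.2. The prisms

For $I\subset\{1,\dots,d\}$, put $t_I=\prod_{i\in I}t_i$ and $x_I=\prod_{i\in I}x_i$. Using $(p,E)$-adic completions, define

$$\mathfrak S_I=\mathfrak S[1/t_I]^\wedge,\qquad \mathbb A_I=\big(\varinjlim\nolimits_\varphi\mathfrak S_I\big)^\wedge,\qquad P_I=\mathbb A_I/E,\qquad \mathcal E_I=(\mathfrak S_I/p^n)[1/E].$$

We omit the index when $I=\emptyset$. Some of these rings may be zero, which does no harm.

The rings $\mathfrak S_I$ and $\mathfrak S_I/p$ are regular and Noetherian, and $\varphi$ is finite free on $\mathfrak S_I$. The prism $(\mathbb A_I,(E))$ is perfect, so $P_I$ is perfectoid and $\mathbb A_I=W(P_I^\flat)$ [BS, §3]. Here $P_I^\flat$ is the $E$-adic completion of the perfection of $\mathfrak S_I/p$.

As an $\mathfrak S_I$-module, $\mathbb A_I$ is the completion of the free module on the monomials $t^a$ with $a_i\in\mathbb Z[1/p]\cap[0,1)$. It is therefore faithfully flat over $\mathfrak S_I$. In particular, $P$ is faithfully flat over $R$. Each $P_I$ is $p$-torsion-free and is the $p$-adic completion of $P[1/x_I]$.

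There are equivalences between categories of finite étale algebras

$$\text{FÉt}(\mathcal E_I)\simeq\text{FÉt}(P_I^\flat[1/E])\simeq\text{FÉt}(P_I[1/p]),\tag{3.1}$$

compatible with enlarging $I$. The first combines invariance under nilpotent thickenings and perfection with [GR, Proposition 5.4.53]. That result says that if a ring is henselian along a nonzerodivisor $f$, then $f$-adic completion does not change the finite étale covers of the locus $f\ne0$. The second is the tilting equivalence [KL, Theorem 3.6.21].

If $C$ corresponds to $Q$ under (3.1), then $Q$ is a perfectoid Tate ring and

$$W_n(Q^\flat)=C\otimes_{\mathcal E_I}(\mathbb A_I/p^n)[1/E].$$

The power-bounded subring $Q^\circ$ is an integral perfectoid ring [BMS, Lemma 3.20], with prism $(W(Q^{\flat\circ}),(E))$.

For a finite flat group $H$ over $P_I$ or $P_I[1/p]$, we write $H^\flat$ for the finite locally constant étale sheaf on $\operatorname{Spec}\mathcal E_I$ corresponding to $H_{P_I[1/p]}$. Thus $H^\flat(C)=H(Q)$.

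### 3.3. The generic fibre

An *étale $\varphi$-module* is a finite $\mathcal E_I$-module $N$ with an isomorphism $F:\varphi^*N\to N$. The Frobenius lift extends uniquely to each étale $\mathcal E_I$-algebra $C$. Put

$$\operatorname{Sol}(N)(C)=\operatorname{Hom}_F(N,C),$$

where $\operatorname{Hom}_F$ denotes linear maps commuting with Frobenius. For a finite locally constant sheaf $L$ of $\mathbb Z/p^n$-modules, put $D(L)=\mathcal Hom(L,\mathcal O)$. By descent, this is an étale $\varphi$-module.

**Lemma 3.2.** *The functors $\operatorname{Sol}$ and $D$ are mutually inverse exact anti-equivalences, compatible with enlarging $I$. Étale locally, every étale $\varphi$-module is a finite direct sum of modules $(\mathcal O/p^a,\varphi)$.*

*Proof.* Let $B$ be a strict henselization of $\mathcal E_I$, and view $F$ as a semilinear map on $N_B$. We claim that $F-1$ is surjective, that its kernel is finite, and that $N_B^{F=1}\otimes_{\mathbb Z/p^n}B\to N_B$ is bijective.

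Suppose first that $pN=0$. Each Fitting ideal $\mathfrak a\subset B/p$ of $N_B$ equals its Frobenius power, so $\mathfrak a=\mathfrak a^2$. It is therefore zero or the unit ideal, and $N_B$ is free over $B/p$. The claim is then the Lang–Katz theorem [Ka, Proposition 4.1.1], together with the surjectivity of $y\mapsto y^p-y$ on $B/p$. The general case follows by induction from $0\to pN\to N\to N/pN\to0$, since $\varphi$ is flat and $B$ is flat over $\mathbb Z/p^n$.

Spreading out gives the local description. The other assertions follow from it, because $\mathcal O^{\varphi=1}=\mathbb Z/p^n$ and $\mathbb Z/p^n$ is self-injective. ∎

**Lemma 3.3.** *Let $M\in\mathcal D(\mathfrak S_I)$ be killed by $p^n$. Let $H$ be a finite flat group of $p$-power order over $P_I$, with an isomorphism $M_{\mathbb A_I}(H)\cong M\otimes\mathbb A_I$. Then there is an isomorphism*

$$\iota_H:H^\flat\xrightarrow{\ \sim\ }\operatorname{Sol}(M[1/E]),$$

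*natural in these data and compatible with enlarging $I$.*

*Proof.* Let $C$ and $Q$ correspond under (3.1). The group $H$ is finite and killed by $p^n$, and $Q^\circ$ is integrally closed in $Q$. Applying Theorem 3.1 over $Q^\circ$ gives

$$H(Q)=H(Q^\circ)=\operatorname{Hom}_{Q^\circ}(\mathbb Z/p^n,H)=\operatorname{Hom}_F(M,W_n(Q^{\flat\circ})).$$

The last group equals $\operatorname{Hom}_F(M,W_n(Q^\flat))$. To see this, consider a Frobenius-equivariant linear map $M\to W_n(Q^\flat)$. Its image is finitely generated, so it lies in $[\bar E]^{-r}W_n(Q^{\flat\circ})$ for some $r$, where $\bar E=E\bmod p$. The image is also stable under $\varphi$. Hence, for any Witt coordinate $w$ of an element of the image, the set $\{w^{p^m}\}_{m\ge0}$ is bounded. This forces $w\in Q^{\flat\circ}$.

Finally, consider the natural map

$$\operatorname{Hom}_F(M,C)\longrightarrow\operatorname{Hom}_F(M,W_n(Q^\flat)).$$

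Both sides are sheaves in $C$. To prove bijectivity, we may thus assume that $C$ is connected and $M\otimes C\cong\bigoplus_j(C/p^{a_j},\varphi)$. Then $Q^\flat$ is connected by (3.1), and both sides are $\bigoplus_j\operatorname{Hom}(\mathbb Z/p^{a_j},\mathbb Z/p^n)$.

All the maps used are natural in the data and in $I$. ∎

### 3.4. Gluing

**Proposition 3.4.** *There is an exact contravariant functor $G\mapsto\mathcal M(G)$ from finite flat groups over $U$ killed by $p^n$ to $\mathcal D(Y)$, with the following property.*

*Suppose that $M=\Gamma(Y,\mathcal M(G))$ lies in $\mathcal D(\mathfrak S)$. Let $H$ be the group over $P$ corresponding to $M\otimes\mathbb A$. Then $H$ and $G$ are isomorphic over $U_P=U\times_R\operatorname{Spec}P$, naturally in $G$.*

*Proof.* **Construction.** If $I\ne\emptyset$, then $\operatorname{Spec}(\mathfrak S_I/E)$ maps to $U$, so we can define $M_I=M_{\mathfrak S_I}(G)$. By Theorem 3.1(1), these modules are compatible with enlarging $I$, and $M_I\otimes\mathbb A_I=M_{\mathbb A_I}(G_{P_I})$. By Theorem 3.1(2) and faithful flatness, $M_I$ lies in $\mathcal D(\mathfrak S_I)$ and is exact in $G$.

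Since $\operatorname{Spec}R[1/p]\subset U$, we can also define

$$L=(G_{P[1/p]})^\flat,\qquad N=D(L).$$

The pullback of $L$ to $\mathcal E_I$ is $(G_{P_I})^\flat$. Applying $D$ to $\iota_{G_{P_I}}$ gives isomorphisms

$$\alpha_I:M_I[1/E]\xrightarrow{\ \sim\ }N\otimes_{\mathcal E}\mathcal E_I.$$

They are compatible with $F$, with morphisms in $G$, and with enlarging $I$.

The Noetherian ring $(\mathfrak S/p^n)[1/t_I]$ has $E$-adic completion $\mathfrak S_I/p^n$. By formal gluing [St, Tag 05ES], the triple $(M_I,N[1/t_I],\alpha_I)$ defines a finite module over this ring, together with a map $F$. These modules are compatible with enlarging $I$. The open sets $t_i\ne0$ cover the closed subscheme $p^n=0$ of $Y$. The modules therefore glue to a coherent sheaf $\mathcal M(G)$ on $Y$, killed by $p^n$.

Membership in $\mathcal D(Y)$ and exactness in $G$ can be checked after the faithfully flat maps

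$$\mathfrak S[1/t_i]\longrightarrow\mathfrak S_{\{i\}}\times\mathfrak S[1/(t_iE)].$$

On the first factor they were established above. On the second they follow from Lemma 3.2. In particular, its local description shows that a nonzero stalk $N_{\mathfrak q}$ has depth $\dim\mathfrak S_{\mathfrak q}-1$, and hence projective dimension $1$.

**Recovering $G$.** By construction, $M[1/E]=N$ and $M\otimes\mathfrak S_I=M_I$ for $I\neq\emptyset$, compatibly with $\alpha_I$. By Theorem 3.1, the second identification gives an isomorphism

$$\beta_I:H_{P_I}\xrightarrow{\ \sim\ }G_{P_I}.$$

Lemma 3.3 for $I=\emptyset$ gives $H^\flat\cong\operatorname{Sol}(N)=L$, and hence an isomorphism

$$\beta_\eta:H_{P[1/p]}\xrightarrow{\ \sim\ }G_{P[1/p]}.$$

Over $P_I[1/p]$, both isomorphisms correspond to $\iota_{G_{P_I}}^{-1}\circ\iota_{H_{P_I}}$. For $\beta_I$, this is the naturality of $\iota$. For $\beta_\eta$, it follows from the definition of $\alpha_I$ and the compatibility of $\iota$ with enlarging $I$.

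The ring $P[1/x_i]$ is $p$-torsion-free with $p$-adic completion $P_{\{i\}}$. Therefore

$$P[1/x_i]=P_{\{i\}}\times_{P_{\{i\}}[1/p]}P[1/(px_i)].$$

The coordinate rings of $G$ and $H$ over $P[1/x_i]$ are finite projective. So $\beta_{\{i\}}$ and $\beta_\eta$ glue to an isomorphism over $P[1/x_i]$. These isomorphisms agree on overlaps and are natural in $G$, since both statements can be checked after inverting $p$. ∎

## 4. Sufficiency of (∗)

Now let $R$ be any regular local ring as in the introduction that satisfies (∗).

### 4.1. Finite flat groups and $p$-divisible groups

The prime-to-$p$ part of a finite flat group over $U$ is étale, and is handled by Zariski–Nagata purity. So we consider groups killed by $p^n$.

Choose a flat local map $R\to R'$ such that $R'$ is complete Noetherian, has maximal ideal $\mathfrak mR'$, and has algebraically closed residue field. Then $R'$ is regular of dimension $d$ and satisfies (∗). The module $\Gamma(G,\mathcal O_G)$ commutes with flat base change. Finite freeness of this module, and exactness of a sequence of finite flat groups, can be checked after faithfully flat base change. We may therefore assume $R=R'$.

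By Proposition 2.2, $\Gamma(Y,\mathcal M(G))$ lies in $\mathcal D(\mathfrak S)$. Let $H$ be the group over $P$ given by Proposition 3.4. Flat base change gives $\Gamma(U_P,\mathcal O)=P$, and then

$$\Gamma(G,\mathcal O_G)\otimes_RP=\Gamma(H_{U_P},\mathcal O)=\Gamma(H,\mathcal O_H).$$

This module is finite projective over $P$. Since $P$ is faithfully flat over $R$, the module $\Gamma(G,\mathcal O_G)$ is finite free. Hence $G$ extends to a finite flat group $\overline G$ over $R$, and $\overline G_P\cong H$ naturally in $G$.

The functor $G\mapsto H$ is exact by Propositions 3.4 and 2.2 and Theorem 3.1(2). So $G\mapsto\overline G$ is exact. This proves (1)⇒(2) in Theorem A.

For (2)⇒(3), let $\mathcal G$ be a $p$-divisible group over $U$. Extend the groups $\mathcal G[p^a]$ and the exact sequences

$$0\to\mathcal G[p^a]\to\mathcal G[p^{a+b}]\to\mathcal G[p^b]\to0.$$

By Hartogs' principle, the extensions form a $p$-divisible group over $R$.

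### 4.2. Abelian schemes

The passage from $p$-divisible groups to abelian schemes is known; see [FC, V.6] and [VZ, Proposition 23]. We include a proof. Over a normal Noetherian base, homomorphisms of abelian schemes extend uniquely from the generic fibre [FC, I.2.7], and so do principal polarizations. In particular, extensions of abelian schemes are unique.

Let $A$ be an abelian scheme over $U$. It is the direct factor of $(A\times A^\vee)^4$ cut out by an idempotent, so it suffices to extend the latter. By Zarhin's trick, we may thus assume that $A$ is principally polarized.

Choose a prime $\ell\ge3$ different from $p$. All the groups $A[\ell^m]$ extend to finite étale groups over $R$. By Galois descent for polarized abelian schemes, we may pass to the local rings of a finite étale cover and assume that $A$ has a level $\ell$ structure. We obtain a morphism $f:U\to\mathcal A$ to the fine moduli scheme, and we must extend $f$.

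We may also assume that $R$ is complete. Indeed, if $f$ extends over $\widehat R$, then $f(U)$ lies in an affine open subset of $\mathcal A$. In that case $f$ extends over $R=\Gamma(U,\mathcal O)$. All these reductions preserve (∗).

Let $Z$ be the normalization of the closure of the graph of $f$ in $\mathcal A\times\operatorname{Spec}R$. It is of finite type and birational over $R$. Put $K=\operatorname{Frac}R$. By the Néron–Ogg–Shafarevich criterion, $A_K$ has good reduction over every discrete valuation ring of $K$ containing $R$. The valuative criterion [St, Tag 0208] shows that $Z$ is proper over $R$.

By §4.1, $A[p^\infty]$ extends to a $p$-divisible group $\mathcal G$ over $R$. Let $A_Z$ be the pullback of the universal abelian scheme. Since $Z$ is normal with function field of characteristic zero, Tate's theorem [Ta, Theorem 4] gives $A_Z[p^\infty]\cong\mathcal G_Z$. Hence the Hodge line bundle is trivial on the closed fibre $Z_k$.

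This line bundle is also ample on $Z_k$, because it is ample on $\mathcal A$ [FC, V.2.5] and $Z_k\to\mathcal A_k$ is finite. So the proper scheme $Z_k$ is finite. Then $Z\to\operatorname{Spec}R$ is finite and birational, and is therefore an isomorphism. This proves (1)⇒(4).

## 5. Necessity of (∗)

We construct a $p$-torsion point that vanishes exactly at the closed point. For a column vector $X=(X_i)$, write $X^{(q)}=(X_i^q)$.

**Lemma 5.1.** *Let $\Lambda$ be a complete Noetherian local ring of residue characteristic $p$. Let $J=(x_1,\dots,x_d)$ be a proper ideal such that*

$$pJ\subset J\cdot(x_1^p,\dots,x_d^p).\tag{5.1}$$

*Then there is a finite flat group $G$ over $\Lambda$, killed by $p$, with a section whose zero scheme is $\operatorname{Spec}\Lambda/J$.*

*Proof.* Let $u=(u_{ij})$ be a $d\times d$ matrix of indeterminates. Let $\sigma$ be the endomorphism of $\mathbb Q_p[u]$ with $\sigma(u_{ij})=u_{ij}^p$. Define a vector of power series without constant terms by

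$$f(X)=X+\frac up\,(\sigma_*f)(X^{(p)})+\frac1p\,(\sigma^2_*f)(X^{(p^2)}).$$

By the functional equation lemma [Ha, §10.2], $f$ is the logarithm of a $d$-dimensional commutative formal group law over $\mathbb Z_p[u]$. At $u=0$, each coordinate of $f$ is $\sum_jX_i^{p^{2j}}/p^j$. So modulo $(p,u)$ the formal group is a product of $d$ one-dimensional groups of height $2$.

From $[p](X)=f^{-1}(pf(X))$ we obtain

$$[p](X)=pX+(1-p^{p-1})\,uX^{(p)}+(\text{terms of degree}>p).$$

Modulo $p$, multiplication by $p$ factors through Frobenius. We can therefore write

$$[p](X)=p\,\alpha(X)+\big(u+\gamma(X)\big)X^{(p)}.$$

Here $\alpha$ is a vector and $\gamma$ is a matrix, and both have entries in the ideal $(X_1,\dots,X_d)$ of $\mathbb Z_p[u][[X]]$.

Substitute $X=x=(x_i)$ and work in $\Lambda[[u]]$. By (5.1), $p\,\alpha(x)=\gamma'x^{(p)}$ for some matrix $\gamma'$ with entries in $J\Lambda[[u]]$. Hence

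$$[p](x)=\big(u+\varepsilon(u)\big)x^{(p)},\qquad\varepsilon\in\operatorname{Mat}_d\big(J\Lambda[[u]]\big).$$

The map $u\mapsto-\varepsilon(u)$ is a contraction of $\operatorname{Mat}_d(\mathfrak m_\Lambda)$ for the $\mathfrak m_\Lambda$-adic topology. Let $u_0$ be its fixed point.

Specializing $u$ to $u_0$ gives a formal group over $\Lambda$ in which $[p](x)=0$. Its closed fibre has height $2d$, so its $p$-torsion $G=\operatorname{Spec}\Lambda[[X]]/([p](X))$ is finite free of rank $p^{2d}$. The section $x\in G(\Lambda)$ has zero scheme $\operatorname{Spec}\Lambda/J$. ∎

**Proposition 5.2.** *Suppose that $R$ is henselian and (∗) fails. Then there is a finite flat group $G$ over $R$, killed by $p$, with a section $s$ whose zero scheme is $\operatorname{Spec}k$.*

*Proof.* Write $p=\sum_ia_ix_i^p+c\,(x_1\cdots x_d)^{p-1}$ with $a_i,c\in R$. Then

$$px_j=\sum_i(a_ix_j)\,x_i^p+\Big(c\prod_{i\ne j}x_i^{p-1}\Big)x_j^p.$$

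Since $d\ge2$, condition (5.1) holds in the subring $\Lambda_0=\mathbb Z[x_i,a_i,c]$ of $R$. Let $\Lambda^h$ be the henselization of $\Lambda_0$ at $\mathfrak m\cap\Lambda_0$. As $R$ is henselian, the inclusion extends to a map $\Lambda^h\to R$.

Consider the functor on $\Lambda^h$-algebras of isomorphism classes of pairs $(G,s)$, where $G$ is a finite flat group killed by $p$ and the zero scheme of $s$ is defined by $(x_1,\dots,x_d)$. This functor commutes with filtered colimits. By Lemma 5.1, it has a point over the completion of $\Lambda^h$. Since $\Lambda_0$ is of finite type over $\mathbb Z$, Artin approximation [Ar, Theorem 1.12] gives a point over $\Lambda^h$. Its base change to $R$ is the required pair. ∎

*End of the proof of Theorem A.* Suppose that $R$ is henselian and (∗) fails. Take $(G,s)$ from Proposition 5.2. We now use the quotient construction of Raynaud and Gabber.

By Raynaud's theorem [BBM, 3.1.1], $G$ is a closed subgroup of a projective abelian scheme $A$ over $R$. Over $U$, the section $s$ generates a closed subgroup $\langle s\rangle\cong\mathbb Z/p$. Put $A'=A_U/\langle s\rangle$. We claim that $A'[p^\infty]$ does not extend to $R$.

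Suppose that it extends to $\mathcal G$. By Hartogs' principle, the quotient isogeny and its complementary isogeny extend to maps

$$q:A[p^\infty]\to\mathcal G,\qquad q':\mathcal G\to A[p^\infty],\qquad qq'=p,\quad q'q=p.$$

The group $\ker q$ is closed in $A[p]$, and $q':\mathcal G[p]\to\ker q$ is an fppf epimorphism. On each fibre this map is faithfully flat. The fibrewise flatness criterion then shows that $\ker q$ is flat over $R$. By Hartogs' principle again, $1\mapsto s$ defines an isomorphism $\mathbb Z/p\cong\ker q$. This is impossible, because $s$ vanishes at the closed point.

So (3) and (4) fail, and hence (2) fails too.

Finally, let $d\ge3$, and suppose that $G_U/\langle s\rangle$ extends to a finite flat group $G'$ over $R$. The local rings of $G'$ at its closed points are complete intersections of dimension $d$. By purity for complete intersections of dimension at least $3$ [SGA2, X.3.4], the finite étale cover $G_U\to G'_U$ extends to a finite étale cover of $G'$. By Hartogs' principle, this cover is $G\to G'$.

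The sections $0$ and $s$ both lift the zero section of $G'$, and they agree at the closed point. Since the cover is étale, they are equal, which is a contradiction. So the first half of (2) already fails. ∎

## 6. The global statements

*Proof of Corollary B.* Assume (1). This condition passes to étale $X$-schemes, so it suffices to treat $X$ itself. Let $X^\circ$ be an open subset containing $X_{\mathbb Q}$ and the generic points of $X_{\mathbb F_p}$. Take an abelian scheme, a finite flat group, or a short exact sequence of finite flat groups over $X^\circ$.

Choose a maximal open subset to which this object extends. Suppose that its complement is nonempty, and let $z$ be a generic point of the complement. Then $z\in X_{\mathbb F_p}$, we have $\dim\mathcal O_{X,z}\ge2$, and the object is defined on the punctured spectrum of $\mathcal O_{X,z}$. By Theorem A it extends over $\mathcal O_{X,z}$. By finite presentation it extends over a neighbourhood of $z$, contradicting maximality. So the object extends to $X$. For a $p$-divisible group, apply this to its truncations as in §4.1. This proves (2) and (3).

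Conversely, suppose that (∗) fails at $z$. Section 5 gives a pair $(A,s)$ over the henselization $\mathcal O_{X,z}^h$. Spread it out to an affine étale neighbourhood $(X',z')$ of $z$. After shrinking $X'$, the zero locus of $s$ is the closure of $z'$. On its complement, $A/\langle s\rangle$ is an abelian scheme. Its $p$-divisible group does not extend to $X'$, since it does not extend over $\mathcal O^h_{X,z}$. Thus $X'$ is neither healthy nor $p$-healthy. ∎

*Proof of Corollary C.* We check (∗) at a point of the special fibre with local ring $R$ of dimension $d\ge2$.

In case (1), we may pass to the strict henselization. There $p$ is a unit times $\prod_{i=1}^d x_i^{e_i}$, where $0\le e_i\le p-1$ for all $i$ and $e_i\le p-2$ for some $i$. This monomial properly divides $(x_1\cdots x_d)^{p-1}$. It therefore does not lie in the socle of $R/(x_1^p,\dots,x_d^p)$.

In case (2), write $\widehat R/p=k[[t_1,\dots,t_d]]/(h)$ with $t_i\mapsto x_i$. Fedder's criterion [Fe] says that this ring is $F$-pure exactly when $h^{p-1}\notin(t_1^p,\dots,t_d^p)$. Since $p\ge3$, we get $h^2\notin(t_1^p,\dots,t_d^p)$. So $h$ generates an ideal of length at least $2$ in $k[[t]]/(t_1^p,\dots,t_d^p)$, which is (∗′). ∎
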